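\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\al}{\alpha}
\newcommand{\lm}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\sm}{\setminus}
\newcommand{\cT}{{\cal T}}
\newcommand{\cC}{{\cal C}}
\newcommand{\pf}{\noindent{\sl Proof.}\ \ }
\newcommand{\qed}{\hfill$\square$\par\medskip}

\begin{document}

\centerline{\Large\bf Descent-Cycling and the Facets of Eigencones}
\vskip3pt
\centerline{\Large\bf for Semisimple Lie Algebras}
\vskip12pt
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

The possible spectra of Hermitian matrices and of their sum form a convex
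polyhedral cone. Every compact Lie group has such a cone $\Gamma$, its
{\it eigencone}, which also records the irreducible modules that occur, after
a dilation, in a tensor product. The inequalities of $\Gamma$ come from
Schubert calculus. This was shown in \cite{Kl} for unitary groups and in
\cite{BS}, \cite{KLM} in general. Belkale and Kumar \cite{BK1}, extending
\cite{B}, reduced the list to the inequalities attached to {\it Levi-movable
Schubert problems with exactly one solution}. Ressayre \cite{R1}, extending
\cite{KTW}, proved that none of these can be omitted.

To write the cone down, one still has to find those Schubert problems.
Belkale and Kumar asked for a description of $\Gamma$ that avoids cohomology
(Problem (A) in \cite[Section 1.3]{BK2}). In type $A$ there is Horn's
recursion, proved in \cite{Kl}, \cite{KT}, and \cite{BK2} reduces the types
$B$ and $C$ to it. For these three types, \cite{R2} obtains the minimal list
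by induction on the rank. These descriptions depend on special properties of
ordinary Grassmannians and do not cover type $D$ or the exceptional types.

A more elementary tool is Knutson's {\it descent-cycling} \cite{Kn}. It
changes a Schubert problem by one simple reflection and preserves the number
of solutions. Every problem that can be reached in this way from the trivial
one has a single solution. The converse is false, and Knutson's computations
show that his rules no longer determine the Schubert calculus of $GL_n$ when
$n=6$. So it is natural to ask which problems can be reached.

In this paper we show that the two questions have a common answer, for all
types and any number of summands:
\begin{itemize}
\item The eigencone is cut out of the dominant cone by the linear forms that
descent-cycling produces from the coordinate forms (Theorem \ref{main}). One
linear condition selects the minimal system among them (Theorem \ref{facets}).
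Neither cohomology nor a recursion on the rank enters this description.
\item On any flag variety $G/P$, a Levi-movable Schubert problem has exactly
one solution {\it if and only if} descent-cycling reduces it to the trivial
problem (Theorem \ref{schubert}). This characterizes, in particular, the
Littlewood--Richardson coefficients that are equal to $1$.
\item The solution of such a problem is given by a fixed sequence of
projections onto panels, which works in every building of the given type
(Theorem \ref{building}). For ordinary Grassmannians, a construction of the
solution by sums and intersections was found by another method in \cite{BCDLT}.
\end{itemize}

The method is that of Nakashima and Zelevinsky \cite{NZ}. They describe the
crystal $B(\infty)$ by starting with the coordinate forms and closing this set
under piecewise-linear transformations $S_k$. One inclusion holds because the
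required property survives each $S_k$. The other is proved by descent: since
the set of forms is closed, a point of the cone can always be replaced by a
simpler one. Here the transformations are Knutson's moves, and the descent
goes from a point on a facet to the eigencone of a Levi subgroup.

Section 2 collects the notation and the known results that we use. The
transformations are defined and the main theorem is proved in Section 3.
Section 4 derives the consequences for Schubert calculus. Sections 5 and 6
work out rank 2 and type $A_n$.

Two further ideas are borrowed. The plan of filling a cone from its boundary,
by induction on Levi subgroups, is taken from Ressayre's work on affine Lie
algebras \cite{R3}. Part (iii) of Proposition \ref{ess} is a weak form of the
known reduction rules \cite{Ro}; it is proved again because the induction
needs it. The new step is Lemma \ref{flip}, which shows that adjacent facets
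differ by descent-cycling.

\section{Preliminaries on Eigencones}

\subsection{Notation}

Let $G$ be a connected complex reductive group with maximal compact subgroup
$K$, Borel subgroup $B$ and Weyl group $W$. We write $\al_i$, $h_i$, $s_i$
$(i\in I)$ for the simple roots, coroots and reflections, $e$ and $w_0$ for the
shortest and the longest element of $W$, and $\rho$ for the half-sum of the
positive roots. Choose coweights $x_i$ with $\lan x_i,\al_k\ran=\delta_{i,k}$.
Let $\mathfrak t$ be the real span of the weight lattice. An invariant inner
product identifies it with a subspace of $\sqrt{-1}\,{\rm Lie}\,K$.

For $J\subset I$, let $P_J$ be the standard parabolic subgroup, $G_J$ its Levi
subgroup, $K_J=K\cap G_J$, and $W_J$ the Weyl group of $G_J$. Let $W^J$ be the
set of $y\in W$ with $ys_k>y$ for all $k\in J$. We abbreviate $I\sm\{i\}$ to
$I\sm i$. An object defined for $G$ carries the subscript $J$ when it is taken
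for $G_J$.

Fix $s\geq2$. Let $E$ be the space of {\it points}
$p=(\lm_1,\dots,\lm_s;\nu)\in\mathfrak t^{s+1}$ such that $\sum_j\lm_j-\nu$ is a
real combination of the $\al_i$, $i\in I$. Let $D\subset E$ be the cone of points
with dominant entries. A point of $D$ is {\it regular} if all its entries are
strictly dominant.

By a {\it tuple} we mean an element $t=(u_1,\dots,u_s;w)$ of the group
$W^{s+1}$, whose unit we denote by $1$. Tuples act on $E$ from the right by
$$p\cdot t=(u_1^{-1}\lm_1,\dots,u_s^{-1}\lm_s;w^{-1}\nu).$$
A tuple is {\it $J$-reduced} if all its entries lie in $W^J$, and
{\it $k$-reduced} if it is $\{k\}$-reduced. Every tuple is uniquely a product
$\bar t\,t'$ with $\bar t$ $J$-reduced and $t'\in(W_J)^{s+1}$. If $t$ is
$J$-reduced and $p\in D$ (resp.\ $p$ is regular), then the entries of $p\cdot t$
are dominant (resp.\ strictly dominant) for $G_J$.

Define linear forms on $E$ by
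\begin{equation}\label{forms}
\vp_{t,i}(p)=\Big\lan x_i,\ \sum_{j=1}^s u_j^{-1}\lm_j-w^{-1}\nu\Big\ran .
\end{equation}
Thus the $\vp_{1,i}$ are the coordinates of $\sum\lm_j-\nu$, and
$\vp_{t,i}(p)=0$ if and only if $p\cdot t\in E_{I\sm i}$. We have
\begin{equation}\label{rules}
\vp_{tt',i}(p)=\vp_{t',i}(p\cdot t),\qquad
\vp_{tt',i}=\vp_{t,i}\ \ \hbox{if }\ t'\in(W_{I\sm i})^{s+1}.
\end{equation}

\begin{lem}\label{unique}
Let $t$ be $(I\sm i)$-reduced. Then $t$ and $i$ are determined by any positive
multiple of $\vp_{t,i}$. The hyperplane $\vp_{t,i}=0$ is not a wall of $D$.
\end{lem}

\pf For a positive root $\beta$, the value of $\vp_{t,i}$ at
$(0,\dots,0;-\beta)$ is $\lan x_i,w^{-1}\beta\ran$. As $w\in W^{I\sm i}$, this
is negative exactly when $w^{-1}\beta$ is a negative root. So $w$ is determined.
Putting $\beta$ in the $j$-th place determines $u_j$ in the same way. Then the
multiple of $\vp_{1,i}$ is known, and hence so is $i$. Finally, on the hyperplane
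any one entry of $p$ can be chosen at will. \qed

\subsection{The eigencone}

The {\it eigencone} of $G$ is
$$\Gamma=\Big\{p\in D:\ \sum_j{\rm Ad}(k_j)\lm_j=\nu\ \hbox{ for some }
k_1,\dots,k_s\in K\Big\}.$$
It is a rational convex polyhedral cone. An integral point of $D$ lies in
$\Gamma$ if and only if $V(N\nu)\subset V(N\lm_1)\otimes\cdots\otimes V(N\lm_s)$
for some $N\geq1$, where $V(\lm)$ is the irreducible module with highest weight
$\lm$ (see \cite{S}, \cite{Ku}).

The cone $\Gamma$ contains the points $(\lm_1,\dots,\lm_s;\sum\lm_j)$ with
dominant $\lm_j$. It contains $(\rho,\dots,\rho;s\rho-\al_k)$ too, since
$s_k\rho=\rho-\al_k$. Hence $\Gamma$ spans $E$. Since $K$ contains $K_J$ and
representatives of $W$, the definition also gives:
\begin{equation}\label{transfer}
\hbox{if }\ p\in D\ \hbox{ and }\ p\cdot t\in\Gamma_J\ \hbox{ for some $t$ and $J$,
then }\ p\in\Gamma .
\end{equation}

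\subsection{Schubert problems}

Let $\vep^y$ $(y\in W)$ be the basis of $H^*(G/B)$ dual to the classes of the
Schubert varieties $X_y=\overline{ByB/B}$. For a tuple $t$, let $n_t$ be the
coefficient of $\vep^w$ in $\vep^{u_1}\cdots\vep^{u_s}$. When
$\ell(w)=\sum\ell(u_j)$, it is the number of points common to general translates
of $X_{w_0u_1},\dots,X_{w_0u_s},X_w$. If $t$ is $J$-reduced, $n_t$ is also the
corresponding intersection number on $G/P_J$. Put
\begin{equation}\label{delta}
\delta_i(t)=\Big\lan x_i,\ (\rho-w^{-1}\rho)-\sum_{j}(\rho-u_j^{-1}\rho)\Big\ran .
\end{equation}
A $J$-reduced tuple is {\it Levi-movable on $G/P_J$} if $n_t\neq0$ and
$\delta_i(t)=0$ for all $i\notin J$. This is the numerical form of the definition
in \cite{BK1}. The structure constants of the Belkale--Kumar product are $n_t$ for
Levi-movable tuples and $0$ for the others.

The next two results will be used only in Section 4.

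\begin{thm}[\cite{R1}]\label{ressayre}
If $t$ is Levi-movable on $G/P_{I\sm i}$ and $n_t=1$, then the inequality
$\vp_{t,i}\geq0$ holds on $\Gamma$ and defines a facet of $\Gamma$.
\end{thm}

\begin{thm}[\cite{Ri}]\label{richmond}
Let $J\subset J'\subset I$, and let $t$ be Levi-movable on $G/P_J$. Write
$t=\bar t\,t'$ with $\bar t$ $J'$-reduced and $t'\in(W_{J'})^{s+1}$. Then $\bar t$
is Levi-movable on $G/P_{J'}$, the tuple $t'$ is Levi-movable on
$G_{J'}/(P_J\cap G_{J'})$, and $n_t=n_{\bar t}\,n_{t'}$, where $n_{t'}$ is computed
for $G_{J'}$.
\end{thm}

\noindent{\bf Main Problem.}\ \ Produce the facets of $\Gamma$, and the
Levi-movable tuples with $n_t=1$, directly from the root system.

\section{Polyhedral Realization of $\Gamma$}

\subsection{Transformations $S_{k,j}$}

For $k\in I$ and $1\leq j\leq s$, let $r_{k,j}$ be the tuple with $s_k$ in the
places $j$ and $s+1$, and $e$ elsewhere. We set
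\begin{equation}\label{S}
S_{k,j}(t)=\begin{cases}
t\,r_{k,j}&\hbox{if $t$ or $t\,r_{k,j}$ is $k$-reduced},\\
t&\hbox{otherwise}.
\end{cases}
\end{equation}
These involutions generate Knutson's descent-cycling relation. We write
$t\sim t'$ if a sequence of them takes $t$ to $t'$, and we put
$$\cT=\{t:\ t\sim1\}.$$

If $t'=t\,r_{k,j}$, then $\vp_{t',i}=\vp_{t,i}$ for $i\neq k$. The $k$-th form is
exchanged according to
\begin{equation}\label{exchange}
\vp_{t,k}+\sum_{i\neq k}\lan h_k,\al_i\ran\,\vp_{t,i}+\vp_{t',k}
=\sum_{m\neq j}\lan h_k,u_m^{-1}\lm_m\ran .
\end{equation}
The left hand side has the shape of the form $\beta_k$ that defines the
transformation $S_k$ in \cite{NZ}.

\begin{lem}\label{moves}
\begin{enumerate}
\item If $t\in\cT$, then $\ell(w)=\sum\ell(u_j)$ and $n_t=1$.
\item If $t$ is $J$-reduced and $t'\in\cT_J$, then $tt'\sim t$.
\item If $u_j=w$ for one $j$, and the other $u_m$ are equal to $e$, then $t\in\cT$.
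\end{enumerate}
\end{lem}

\pf (i) This is Knutson's lemma. The condition on lengths is clearly preserved by
(\ref{S}). Let $\partial_k$ be the divided difference operator on $H^*(G/B)$
\cite{BGG}. It sends $\vep^y$ to $\vep^{ys_k}$ if $ys_k<y$, and to $0$ otherwise,
and it commutes with multiplication by elements of its kernel. If $t$ is
$k$-reduced, then
$$\partial_k\Big(\vep^{u_js_k}\prod_{m\neq j}\vep^{u_m}\Big)=\prod_m\vep^{u_m}.$$
Comparing the coefficients of $\vep^w$ gives $n_{tr_{k,j}}=n_t$. Also $n_1=1$.

(ii) For $y\in W^J$, $y'\in W_J$ and $k\in J$, we have $yy's_k>yy'$ if and only if
$y's_k>y'$. So left multiplication by $t$ commutes with the $S_{k,j}$ for $k\in J$.

(iii) Apply the $S_{k,j}$ to $1$ along a reduced word for $w$. \qed

\subsection{Main theorem}

Let
$$\Xi=\{\vp_{t,i}:\ t\in\cT,\ i\in I\}$$
be the set of forms obtained from the coordinate forms by the transformations
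$S_{k,j}$.

\begin{thm}\label{main}
For every $G$ and every $s\geq2$, the eigencone $\Gamma$ is equal to
$$\Sigma=\{p\in D:\ \vp(p)\geq0\ \hbox{ for all }\ \vp\in\Xi\}.$$
\end{thm}

\pf We prove here that $\Gamma\subset\Sigma$. The opposite inclusion is contained
in Proposition \ref{ess} below.

It suffices to consider an integral point $p$ with
$V(\nu)\subset\bigotimes V(\lm_j)$. There is then a non-zero invariant multilinear
form $\Theta$ on $V(\lm_1)\times\cdots\times V(\lm_s)\times V(\nu)^*$. Let
$\mathfrak b^-$ be the opposite Borel subalgebra. For a tuple $t$, let
$M_j(t)\subset V(\lm_j)$ and $M_{s+1}(t)\subset V(\nu)^*$ be the
$\mathfrak b^-$-submodules generated by the extremal vectors of weights
$u_j^{-1}\lm_j$ and $-w^{-1}\nu$. Call $t$ {\it good} if $\Theta$ does not vanish on
$M_1(t)\times\cdots\times M_{s+1}(t)$.

The form $\Theta$ has weight $0$, and each weight of $M_j(t)$ is at most the weight
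of its generator. So for a good $t$, the vector $\sum u_j^{-1}\lm_j-w^{-1}\nu$ is a
sum of positive roots, and all $\vp_{t,i}(p)$ are nonnegative. The tuple $1$ is good,
because $M_j(1)=V(\lm_j)$ for $j\leq s$ and $V(\nu)^*$ is irreducible. It remains to
show that if $t$ is $k$-reduced, then $t$ and $t'=t\,r_{k,j}$ are both good or both
not good.

Let $\mathfrak p$ be spanned by $\mathfrak b^-$ and a root vector $e_k$ of weight
$\al_k$. An extremal vector $v_\mu$ with $\lan h_k,\mu\ran\geq0$ is killed by $e_k$.
Hence $U(\mathfrak b^-)v_\mu$ is $\mathfrak p$-stable, and it equals
$U(\mathfrak p)v_{s_k\mu}$. Apply this to $\mu=u_m^{-1}\lm_m$ and to
$\mu=-s_kw^{-1}\nu$. We find that the spaces
\begin{equation}\label{stable}
M_1(t),\ \dots,\ M_s(t),\ M_{s+1}(t')
\end{equation}
are $\mathfrak p$-stable, and that
$$M_{s+1}(t')=U(\mathfrak p)M_{s+1}(t),\qquad M_j(t)=U(\mathfrak p)M_j(t').$$
If all arguments of $\Theta$ but one run over $\mathfrak p$-stable subspaces, then the
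values of the remaining argument for which $\Theta$ vanishes identically form a
$\mathfrak p$-stable subspace. Therefore each of $t$ and $t'$ is good exactly when
$\Theta$ does not vanish on the product of the spaces (\ref{stable}). \qed

\subsection{Essential pairs}

\begin{df}
A pair $(t,i)$ is {\it essential} if $t$ is $(I\sm i)$-reduced and
\begin{itemize}
\item[{\rm(a)}] $\vp_{t,i}\geq0$ on $\Gamma$;
\item[{\rm(b)}] there is a regular point $q\in D$ with $q\cdot t\in\Gamma_{I\sm i}$.
\end{itemize}
We call $q$ a {\it witness} of the pair.
\end{df}

By what we have just proved, (a) is automatic for $t\in\cT$.

Here are the first examples. Take $y\in W^{I\sm i}$, and let $t$ have $u_j=w=y$ and
$u_m=e$ for $m\neq j$. Then $t\in\cT$ by Lemma \ref{moves} (iii). The point with
$$\lm_j=N\rho,\qquad\lm_m=\rho\ \ (m\neq j),\qquad\nu=N\rho+(s-1)y\rho$$
is regular for large $N$. It is a witness, since the last entry of its image under $t$
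is the sum of the other entries. We call these essential pairs {\it basic}.

\begin{prop}\label{ess}
\begin{enumerate}
\item $\Gamma$ is the set of $p\in D$ such that $\vp_{t,i}(p)\geq0$ for all essential
pairs $(t,i)$.
\item If $(t,i)$ is essential, then $t\in\cT$.
\item If $(t,i)$ is essential, $p\in\Gamma$ and $\vp_{t,i}(p)=0$, then
$p\cdot t\in\Gamma_{I\sm i}$.
\end{enumerate}
\end{prop}

\pf We use induction on $|I|$. For $I=\emptyset$ we have $\Gamma=E$, and there is
nothing to prove. Assume (i)--(iii) for all $G_J$ with $J\neq I$. Let $\cC$ be the
polyhedral cone cut out of $D$ by the essential pairs $(t,i)$ {\it with $t\in\cT$}.
Then $\Gamma\subset\cC$. The following lemma is the closure property of this system
of inequalities.

\begin{lem}\label{flip}
Let $(t,i)$ be essential with $t\in\cT$, let $q$ be a witness, and put $J=I\sm i$.
Let $(t',l)$ be an essential pair for $G_J$ such that $\vp_{t',l}(q\cdot t)=0$. Then
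there is an essential pair $(\tilde t,l)$ with $\tilde t\in\cT$ and
$\vp_{\tilde t,l}=\vp_{tt',l}$.
\end{lem}

\pf By (ii) for $G_J$ and Lemma \ref{moves} (ii), we have $tt'\in\cT$. By (iii) for
$G_J$,
\begin{equation}\label{ridge}
q\cdot tt'\in\Gamma_{J\sm l}.
\end{equation}
Put $J'=I\sm l$, so that $J'\sm i=J\sm l$, and factor
$$tt'=\tilde t\,t'',\qquad\tilde t\ \hbox{ $J'$-reduced},\quad t''\in(W_{J'})^{s+1}.$$
Then $\vp_{\tilde t,l}=\vp_{tt',l}$ by (\ref{rules}). This form vanishes at $q$, so
$q\cdot\tilde t$ is a regular point of $D_{J'}$. From (\ref{ridge}) and
(\ref{transfer}), applied to $G_{J'}$, we get
\begin{equation}\label{newwit}
q\cdot\tilde t\in\Gamma_{J'}.
\end{equation}

We claim that $(t'',i)$ is an essential pair for $G_{J'}$. The tuple $tt'$ is
$(J\sm l)$-reduced, hence so is $t''$. By (\ref{ridge}), $q\cdot\tilde t$ is a
witness. To check condition (a), take $p'\in\Gamma_{J'}$ and put
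$$q'=q+\epsilon\,p'\cdot\tilde t^{\,-1}.$$
Since $q$ is regular, $q'\in D$ for small $\epsilon>0$. By (\ref{newwit}) and
convexity, $q'\cdot\tilde t\in\Gamma_{J'}$. So $q'\in\Gamma$ by (\ref{transfer}).
Using (\ref{rules}) and $\vp_{t,i}(q)=0$, we obtain
$$0\leq\vp_{t,i}(q')=\epsilon\,\vp_{tt',i}(p'\cdot\tilde t^{\,-1})
=\epsilon\,\vp_{t'',i}(p').$$
This proves the claim.

Now (ii) for $G_{J'}$ gives $t''\in\cT_{J'}$. By Lemma \ref{moves} (ii),
$$\tilde t\sim\tilde t\,t''=tt'\sim1.$$
Thus $\tilde t\in\cT$, and $(\tilde t,l)$ is essential with witness $q$ by
(\ref{newwit}). \qed

\begin{lem}\label{descent}
Let $(t,i)$ be essential with $t\in\cT$. If $p\in\cC$ and $\vp_{t,i}(p)=0$, then
$p\cdot t\in\Gamma_{I\sm i}$. In particular, $p\in\Gamma$.
\end{lem}

\pf Put $J=I\sm i$, choose a witness $q$, and let $q_\theta=(1-\theta)q+\theta p$
for $0\leq\theta\leq1$. All the points $q_\theta\cdot t$ lie in $D_J$. Let $\theta_0$
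be the largest $\theta$ with $q_\theta\cdot t\in\Gamma_J$, and suppose that
$\theta_0<1$. Then $q_{\theta_0}$ is regular, so it is again a witness of $(t,i)$.

By (i) for $G_J$, there is an essential pair $(t',l)$ for $G_J$ such that the affine
function $\theta\mapsto\vp_{t',l}(q_\theta\cdot t)$ vanishes at $\theta_0$ and is
negative for $\theta>\theta_0$. Apply Lemma \ref{flip} with the witness
$q_{\theta_0}$. It gives one of the inequalities defining $\cC$ for which
$$\vp_{\tilde t,l}(p)=\vp_{t',l}(p\cdot t)<0.$$
This contradicts $p\in\cC$. Hence $\theta_0=1$. The last assertion follows from
(\ref{transfer}). \qed

We return to the proposition and show that $\cC=\Gamma$. Let $Z\subset E$ be the
subspace of points with $W$-invariant entries. It lies in $\Gamma$, all the forms
$\vp_{t,i}$ vanish on it, and the cone $D/Z$ is simplicial. Each extreme ray of $D/Z$
is spanned by a point with one non-zero entry, a fundamental weight $\varpi_k$ taken
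in the span of the roots.

None of these points lies in $\cC$. If the entry is $\nu$, then
$\vp_{1,k}=-\lan x_k,\varpi_k\ran<0$. If the entry is $\lm_j$, take the basic pair
$(t,k)$ in which $u_j=w$ is the shortest element of $w_0W_{I\sm k}$. Then
$\vp_{t,k}=\lan x_k,w_0\varpi_k\ran<0$. In both cases we have used that the inverse of
an indecomposable Cartan matrix has positive entries.

An extreme ray of $\cC/Z$ on which none of the forms $\vp_{t,i}$ defining $\cC$
vanishes would be an extreme ray of $D/Z$. So one of them vanishes on each extreme ray,
and that ray lies in $\Gamma/Z$ by Lemma \ref{descent}. Since $\Gamma$ is convex,
$\cC=\Gamma$. This proves (i).

Next let $(t,i)$ be any essential pair, with witness $q$. The convex cone
$\Gamma_{I\sm i}$ spans $E_{I\sm i}$, and so do its points in any neighborhood of
$q\cdot t$. By (\ref{transfer}), the points of $\Gamma$ on the hyperplane
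$\vp_{t,i}=0$ therefore span this hyperplane. Thus $\vp_{t,i}\geq0$ defines a facet of
$\Gamma=\cC$, and $\vp_{t,i}$ is a positive multiple of one of the forms defining
$\cC$. By Lemma \ref{unique}, this form is not a wall of $D$ and it belongs to the same
pair $(t,i)$. Hence $t\in\cT$, which is (ii). Now (iii) is Lemma \ref{descent}. \qed

Parts (i) and (ii) give $\Sigma\subset\Gamma$, and the proof of Theorem \ref{main} is
complete.

\section{Schubert Problems with One Solution}

\subsection{The minimal system of inequalities}

\begin{thm}\label{facets}
For an $(I\sm i)$-reduced tuple $t$, the following conditions are equivalent:
\begin{enumerate}
\item the pair $(t,i)$ is essential;
\item $t\in\cT$ and $\delta_i(t)=0$;
\item $t$ is Levi-movable on $G/P_{I\sm i}$ and $n_t=1$;
\item the inequality $\vp_{t,i}\geq0$ holds on $\Gamma$ and defines a facet.
\end{enumerate}
The pairs satisfying {\rm(ii)} are thus in bijection with the facets of $\Gamma$ that
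do not lie in a wall of $D$.
\end{thm}

\pf (i) $\Rightarrow$ (ii). We know that $t\in\cT$. For a witness
$q=(\lm_1,\dots,\lm_s;\nu)$ we can write
\begin{equation}\label{herm}
w^{-1}\nu=\sum_j{\rm Ad}(k_j)\,u_j^{-1}\lm_j,\qquad k_j\in K_{I\sm i}.
\end{equation}
For $m\geq1$, let $\mathfrak u_m$ be the sum of the root spaces of the roots $\al$ with
$\lan x_i,\al\ran=m$, and let $N_m(y)$ be the number of these roots with $y\al<0$. The
space $\mathfrak u_m$ is stable under $K_{I\sm i}$, and each term of (\ref{herm}) acts
on it as a Hermitian operator. Since $q$ is regular, these operators have $N_m(w)$ and
$N_m(u_j)$ negative eigenvalues, respectively. The number of negative eigenvalues is
subadditive, so
$$N_m(w)\leq\sum_jN_m(u_j).$$
Summing over $m$ gives $\ell(w)\leq\sum\ell(u_j)$, which is an equality by Lemma
\ref{moves} (i). Hence there is equality for every $m$. Now
$\sum_m m\,N_m(y)=\lan x_i,\rho-y^{-1}\rho\ran$, and therefore $\delta_i(t)=0$.

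The implication (ii) $\Rightarrow$ (iii) follows from Lemma \ref{moves} (i), and
(iii) $\Rightarrow$ (iv) is Theorem \ref{ressayre}. The implication
(iv) $\Rightarrow$ (i) and the last assertion follow from Proposition \ref{ess} (i) and
Lemma \ref{unique}. \qed

\subsection{Arbitrary flag varieties}

\begin{thm}\label{schubert}
Let $J\subset I$, and let $t$ be Levi-movable on $G/P_J$. Then $n_t=1$ if and only if
$t\in\cT$. Equivalently, the structure constant of the Belkale--Kumar product attached
to a $J$-reduced tuple $t$ equals $1$ if and only if $t\in\cT$ and $\delta_i(t)=0$ for
all $i\notin J$.
\end{thm}

\pf If $t\in\cT$, then $n_t=1$ by Lemma \ref{moves} (i). We prove the converse by
induction on $|I\sm J|$. If $J=I$, then $t=1$. Otherwise choose $i\notin J$ and factor
$t=\bar t\,t'$ as in Theorem \ref{richmond}, with $J'=I\sm i$. Both factors are
Levi-movable, and $n_{\bar t}=n_{t'}=1$. Then $\bar t\in\cT$ by Theorem \ref{facets},
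and $t'\in\cT_{J'}$ by induction. By Lemma \ref{moves} (ii), $t\in\cT$. \qed

Recall that $G/P_{I\sm i}$ is {\it cominuscule} if $\lan x_i,\al\ran\leq1$ for all
roots $\al$. The examples are the ordinary and Lagrangian Grassmannians, the spinor
varieties of type $D$, the quadrics, and one variety for each of $E_6$ and $E_7$.

\begin{cor}\label{comin}
If $G/P_{I\sm i}$ is cominuscule and $t$ is $(I\sm i)$-reduced, then $n_t=1$ if and
only if $t\in\cT$.
\end{cor}

\pf Here $\delta_i(t)=\ell(w)-\sum\ell(u_j)$, so every $t$ with $n_t\neq0$ is
Levi-movable. \qed

\subsection{Constructing the solution}

Let $\Delta$ be a building with Weyl group $W$ and Weyl distance $d$ (see \cite{AB}).
For chambers $a$ and $c$, let ${\rm pr}_k(a,c)$ be the projection of $a$ onto the
$k$-panel of $c$. It is the chamber of this panel nearest to $a$, and its distance
from $a$ is the shorter of $d(a,c)$ and $d(a,c)s_k$.

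\begin{thm}\label{building}
Let $t$ be Levi-movable on $G/P_J$ with $n_t=1$. There is a sequence
$(k_1,b_1),\dots,(k_N,b_N)$ in $I\times\{1,\dots,s+1\}$, depending only on $t$, with
the following property. For any building $\Delta$ with Weyl group $W$ and any chambers
$a_1,\dots,a_{s+1}$, put $c_0=a_{s+1}$ and $c_m={\rm pr}_{k_m}(a_{b_m},c_{m-1})$. Then
$c=c_N$ satisfies, in the Bruhat order,
\begin{equation}\label{incid}
d(a_j,c)\leq w_0u_j\quad(1\leq j\leq s),\qquad d(a_{s+1},c)\leq w .
\end{equation}
\end{thm}

\pf By Theorem \ref{schubert}, $t\in\cT$. For the tuple $1$, the chamber $c=a_{s+1}$
satisfies (\ref{incid}). So it suffices to follow one non-trivial move $S_{k,j}$.

Denote the bounds in (\ref{incid}) before the move by $v_1,\dots,v_{s+1}$. By
(\ref{S}), exactly one index $b'$ has $v_{b'}s_k>v_{b'}$. The move multiplies by $s_k$
the bound $v_{b'}$ and one other bound $v_b$, where $\{b,b'\}=\{j,s+1\}$. Let $c$
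satisfy the old bounds, and put $c'={\rm pr}_k(a_b,c)$. By the lifting property of the
Bruhat order, $d(a_b,c')\leq v_bs_k$. For $m\neq b$, the element $d(a_m,c')$ is
$d(a_m,c)$ or $d(a_m,c)s_k$, so it is at most the longer of $v_m$ and $v_ms_k$. These
are the new bounds. \qed

If $\Delta$ is the building of $G$, then (\ref{incid}) says that $c\in G/B$ lies in
the given translates of the Schubert varieties. For general $a_j$, the image of $c$ in
$G/P_J$ is therefore the unique solution of the Schubert problem.

\medskip
\noindent{\bf Remarks.}\ (a) Section 3 and the implications
(i) $\Rightarrow$ (ii) $\Rightarrow$ (iii) of Theorem \ref{facets} use neither
\cite{BK1} nor \cite{R1}. They give another proof that the Belkale--Kumar inequalities
define $\Gamma$.

(b) The proof gives no useful bound on the number of moves. In particular, we do not
know whether a number polynomial in the rank and in $s$ is always enough.

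\section{Rank 2 case}

Let $G$ be simple of rank 2, let $s=2$, and let $m\in\{3,4,6\}$ be the order of
$s_1s_2$. Write $I=\{i,k\}$. The set $W^{I\sm i}$ has one element of each length
$0,1,\dots,m-1$. For $a+b\leq m-1$, let $[a,b]$ be the $(I\sm i)$-reduced tuple whose
entries have lengths $a$, $b$ and $a+b$.

\begin{thm}\label{rank2}
We have $[a,b]\in\cT$ if and only if $ab=0$ or $a+b=m-1$. All these tuples define
facets of $\Gamma$.
\end{thm}

\pf If $ab=0$, the pair $([a,b],i)$ is basic. So let $a,b\geq1$, and write
$t=[a,b]=(u,v;w)$. The moves $S_{i,j}$ fix $t$, and the moves $S_{k,j}$ take it to
$$t_1=(us_k,v;ws_k),\qquad t_2=(u,vs_k;ws_k).$$

Suppose that $a+b\leq m-2$. Then $ws_ks_i>ws_k$, while $vs_i<v$ and $us_i<u$. Hence
the moves $S_{i,j}$ also fix $t_1$ and $t_2$. The class of $t$ is $\{t,t_1,t_2\}$, and
it does not contain $1$.

If $a+b=m-1$, then $t_1=(y,w_0y;w_0)$ with $y=us_k$. For any $y\in W$ and $l\in I$ with
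$ys_l>y$, the move $S_{l,2}$ followed by $S_{l,1}$ takes $(y,w_0y;w_0)$ to
$(ys_l,w_0ys_l;w_0)$. So $t\sim(w_0,e;w_0)\sim1$. Finally,
$\delta_i(t)=\delta_i(t_1)=0$ by (\ref{delta}), and Theorem \ref{facets} applies. \qed

Counting both values of $i$, we get $6(m-1)$ inequalities besides dominance. This gives
$12$, $18$ and $30$ for $A_2$, $B_2$ and $G_2$, in agreement with \cite{KLM}.

Theorem \ref{rank2} also shows that Levi-movability cannot be dropped from Theorem
\ref{schubert}. On the flag variety ${\bf P}^3$ of $Sp_4$, the square of the hyperplane
class is the class of a line. So $t=[1,1]$ has $n_t=1$, but $t\notin\cT$.

\section{$A_n$-case}

Let $G=SL_{n+1}$ and $s=2$, and write permutations in one-line notation. A triple is
$k$-reduced if each of its three permutations increases from position $k$ to position
$k+1$. A move interchanges the entries in these two positions, in the last permutation
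and in one of the other two. It is allowed if the triple is $k$-reduced either before
or after the interchange.

For a partition $\lm$ inside the $r\times(n+1-r)$ rectangle, let $w_\lm$ be the
permutation with $w_\lm(a)=\lm_{r+1-a}+a$ for $a\leq r$ whose remaining values are in
increasing order. For $t=(w_\lm,w_\mu;w_\nu)$, the number $n_t$ is the
Littlewood--Richardson coefficient $c_{\lm\mu}^{\nu}$. Corollary \ref{comin} becomes:

\begin{thm}\label{LR}
We have $c_{\lm\mu}^{\nu}=1$ if and only if a sequence of these moves takes
$(w_\lm,w_\mu;w_\nu)$ to the triple of identity permutations.
\end{thm}

For example, let $n=5$, $r=3$, $\lm=\mu=(2,1)$ and $\nu=(3,3)$. The following moves end
at a tuple covered by Lemma \ref{moves} (iii), and so $c_{\lm\mu}^{\nu}=1$.
$$
\begin{array}{c|ccc}
\hbox{move}&u_1&u_2&w\\ \hline
&135246&135246&156234\\
S_{2,1}&153246&135246&165234\\
S_{4,1}&153426&135246&165324\\
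S_{3,2}&153426&132546&163524\\
S_{5,1}&153462&132546&163542\\
S_{4,2}&153462&132456&163452\\
S_{4,1}&153642&132456&163542\\
S_{3,1}&156342&132456&165342\\
S_{2,2}&156342&123456&156342
\end{array}
$$

In this type the projections of Theorem \ref{building} are linear algebra. For complete
flags $F$ and $C$, the flag ${\rm pr}_k(F,C)$ is obtained from $C$ by replacing $C_k$
with
$$C_{k-1}+(F_a\cap C_{k+1}),$$
where $a$ is the least index for which this space differs from $C_{k-1}$. Thus the
solution of every Grassmannian problem with $c_{\lm\mu}^{\nu}=1$ is built from the given
flags by sums and intersections, as was first shown in \cite{BCDLT}. Theorem
\ref{building} gives such a construction for all Levi-movable problems with one
solution, in all types.

\end{document}
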